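\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\hsm}{\mathbin{\hat\wedge}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ann}{ann}

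\begin{document}

\title{Notions of good group and the complex bordism of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that a finite group with even Morava $K$-theory is good in the sense of Hopkins, Kuhn, and Ravenel. For every odd prime $p$, an extraspecial group of order $p^5$ has even Morava $K$-theory at all heights, but at no height $n\ge2$ is this generated by transferred Euler classes. We also show that evenness depends on the height, by constructing at every prime a group whose Morava $K$-theory is even at heights $1$ and $2$ only. Finally, we prove that a centralizer with odd Morava $K$-theory forces the complex bordism of a finite group to have large projective dimension, and we deduce that Landweber's conjecture on this dimension fails at every prime.
\end{abstract}

\maketitle

\section{Introduction}

The complex $K$-theory of the classifying space of a finite group $G$ lies in even degrees and is built from representations. Hopkins, Kuhn, and Ravenel~\cite{hkr} proposed that the Morava $K$-theories $K(n)^*(BG)$ behave in the same way. Kriz~\cite{kriz} showed that they need not, and since then the groups that do behave well have been called good. This word is used for three conditions, which we separate as follows.
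\begin{enumerate}
\item $G$ is \emph{HKR-good at height $n$} if $K(n)^*(BG)$ is spanned over $K(n)^*$ by the transferred Euler classes $\tr_H^Ge(\rho)$, where $\rho$ is a complex representation of a subgroup $H$.
\item $G$ is \emph{$n$-even} if $K(n)^*(BG)$ vanishes in odd degrees.
\item $G$ is \emph{good} if it is $n$-even for all $n$.
\end{enumerate}
Barthel and Stapleton~\cite{bs} prove that $G$ is good as soon as it is $n$-even for infinitely many $n$, and that this happens exactly when $BP^*(BG)$ is even and Landweber flat. They record the conjecture that good groups are HKR-good~\cite[\S3.4]{bs}. This would be a form of Brauer induction at every height: whenever Morava $K$-theory is even, representation theory would account for all of it. Our first result is that the conjecture is false.

Let $P$ be the group of upper unitriangular $3\times3$ matrices over $\F_p$, and let $P_m$ be the central product of $m$ copies of $P$. This is an extraspecial group of order $p^{1+2m}$.

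\begin{theorem*}
Let $m\ge2$ if $p$ is odd, and $m\ge3$ if $p=2$. Then $P_m$ is $2$-even, but it is not HKR-good at any height $n\ge2$. For $p$ odd, $P_2$ is good.
\end{theorem*}

The missing classes come from $K(n)$-local duality, which provides transfers along all homomorphisms, including surjective ones. We transfer products of Chern classes along $P\times P_{m-1}\to P_m$ and restrict the result to the center. There the transfer becomes a convolution, which can be evaluated by a residue.

The characterization of good groups in~\cite{bs} involves infinitely many heights. Every finite group is $1$-even, and an $n$-even group is $(n-1)$-even~\cite{bscent}. One might therefore hope that height $2$, the first at which odd classes can occur, already decides whether a group is good. It does not.

\begin{theorem*}
For every prime $p$, there is a finite $p$-group which is $n$-even if and only if $n\le2$.
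\end{theorem*}

This rests on a closure property which is special to height $2$, where the Lubin--Tate ring has global dimension $2$. We show that every quotient of a power of $P$ by a central subgroup is $2$-even. The centralizers in these groups need not be $2$-even, and this is visible one height up.

Our last result concerns homology. Write $MU_*(BG)$ for the bordism module of free stably complex $G$-manifolds, and recall that the rank of $G$ is the largest rank of an elementary abelian subgroup. Landweber~\cite{landweber} proved that $MU_*(BG)$ has projective dimension at most $1$ over $MU_*$ exactly when $G$ has rank at most $1$. The conjecture that the projective dimension always equals the rank goes back to that work, and it is known for elementary abelian groups~\cite{jw,jwy}. We find that it is tied to goodness.

\begin{theorem*}
Suppose that a finite group $G$ has an abelian $p$-subgroup of rank $r\ge1$ whose centralizer is not good. Then $MU_*(BG)$ has projective dimension at least $r+1$.
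\end{theorem*}

\begin{corollary*}
For every prime $p$, there is a group of order $p^{13}$ and rank $9$ whose complex bordism has projective dimension at least $10$.
\end{corollary*}

\subsection{Relation to the literature}

Groups that are not good were first found by Kriz~\cite{kriz} and Kriz--Lee~\cite{krizlee}. The examples of Kriz and Lee have odd classes at all heights $n\ge2$, so they do not separate the three conditions. Many groups are known to be HKR-good; see~\cite{schuster} for a survey.

The closest precursor of the first theorem is the work of Schuster and Yagita~\cite{sy1} and of Guillot~\cite{guillot}. It shows that transferred Euler classes do not generate the complex cobordism or the Chow ring of $BP_3$ at $p=2$. A counterexample to the conjecture requires a failure of generation together with evenness. Schuster and Yagita also computed the Morava $K$-theory of some small extraspecial $2$-groups~\cite{sy2}. Our proof that $P_2$ is good uses a criterion of Kriz, and the argument for Proposition~\ref{prop:perm} is modeled on his analysis of extensions with quotient $\Z/p$.

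The other tools are Strickland's duality formalism~\cite{strickland}, the Eilenberg--Moore theorem of Hopkins and Lurie~\cite{hl}, and the transchromatic character maps of~\cite{stapleton,bscent}. The commutator condition in Lemma~\ref{lem:odd} and the $2$-form used in Corollary~\ref{cor:landweber} come from the work of Saltman~\cite{saltman} and Bogomolov~\cite{bogomolov} on Noether's problem.

Two limits of our results should be noted. At $p=2$ we separate evenness from HKR-goodness at height $2$ only, since we do not prove that $P_3$ is good. We also do not decide whether some fixed height $n\ge3$ detects goodness.

\subsection{Outline}

Section~\ref{sec:prelim} recalls what we need about transfers and characters. In Section~\ref{sec:two} we study central extensions at height $2$ and prove the second theorem. Section~\ref{sec:extra} treats extraspecial groups and completes the proof of the first. Section~\ref{sec:bordism} contains the results on complex bordism.

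\subsection{Notation and conventions}

Fix a prime $p$, and put $k=\overline{\F}_p$ and $W=W(k)$. We write $E=E_n$ for Morava $E$-theory, with $E^0=W\ps{u_1,\ldots,u_{n-1}}$, and we put $I_h=(p,u_1,\ldots,u_{h-1})$ and $\fm=I_n$. For an $E$-module $M$, the iterated cofiber of $p,u_1,\ldots,u_{h-1}$ is $M/I_h$, and the $E$-linear dual is $M^\vee$.

Chern classes are placed in degree $0$. We use the $p$-typical coordinate on the formal group $\G$ for which the Hazewinkel generators map to $u_1,\ldots,u_{n-1},1,0,\ldots$, and we denote the group law by $+_\G$. Thus $E^0(B\Z/p)=E^0\ps{t}/[p](t)$, and the invariant differential is
\begin{equation}\label{eq:omega}
\omega(t)=(1+u_1t^{p-1}+\cdots)\,dt\qquad(n\ge2).
\end{equation}
The ring of functions on a finite scheme $X$ is $\cO(X)$. All groups are finite.

\section{The Morava $E$-theory of finite groups}\label{sec:prelim}

This section collects known results in the form in which they will be used. Recall from~\cite[\S8]{hs} that $BG$ is $K(n)$-locally dualizable. Hence $E^{BG}$ is a perfect $E$-module, and $E\wedge BG_+\to(E^{BG})^\vee$ is a $K(n)$-equivalence. Moreover, $G$ is $n$-even if and only if $E^*(BG)$ is even and free. In that case $E^*(BG)/\fm$ is obtained from $K(n)^*(BG)$ by extension of scalars.

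\subsection{Transfers along surjections}

The $K(n)$-local self-duality of classifying spaces assigns to every homomorphism $f\colon H\to G$ an $E^*$-linear map $f_!\colon E^*(BH)\to E^*(BG)$, functorially in $f$.

\begin{proposition}[{Strickland~\cite[\S\S8--9]{strickland}}]\label{prop:push}
\leavevmode
\begin{enumerate}
\item Let $f\colon H\to G$ be surjective, let $G'\subseteq G$ be a subgroup, and let $f'\colon H'\to G'$ be the restriction of $f$ to $H'=f^{-1}(G')$. Then $f_!(y)|_{G'}=f'_!(y|_{H'})$.
\item The transfer along the second projection $\Z/p\times\Z/p\to\Z/p$ is $\theta\otimes1$, where
\[
\theta\colon E^0\ps{s}/[p](s)\longrightarrow E^0,\qquad \theta(g)=\Res\frac{g(s)\,\omega(s)}{[p](s)}.
\]
\end{enumerate}
\end{proposition}

The first statement is base change for a homotopy cartesian square of groupoids. In the second, the residue is the coefficient of $s^{-1}ds$, computed in the $\fm$-adic completion of $E^0\ps{s}[s^{-1}]$.

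\subsection{Characters}

By~\cite[Thm.~C]{hkr}, for $N$ large the restriction maps along all homomorphisms $(\Z/p^N)^n\to G$ are jointly injective on $\Q\otimes E^0(BG)$. If $G$ is $n$-even, they are therefore jointly injective on $E^0(BG)$.

Now let $0<h<n$ and put $L_h=L_{K(h)}E$. The transchromatic character theorem~\cite{stapleton}, in the spectrum level form of~\cite{bscent}, provides an even periodic $L_h$-algebra $C_h$ and an equivalence of algebras
\begin{equation}\label{eq:char}
C_h\wedge_EE^{BG}\simeq\prod_{[g]}C_h\wedge_{L_h}L_h^{BC_G(g)}.
\end{equation}
The product runs over the conjugacy classes of commuting $(n-h)$-tuples $g$ of elements of $p$-power order. The ring $C_h^0$ is flat over $E^0$ and faithfully flat over $L_h^0$. Over it, the $p$-divisible group of $\G$ splits as the sum of a formal group and $(\Q_p/\Z_p)^{n-h}$.

Choose a map from $C_h^0$ to a field $\Omega$ whose kernel meets $E^0$ in $I_h$. Let $g$ be a tuple as above, generating the abelian group $B$. Projecting to the factor of $g$ and restricting to the base point gives a ring map
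\[
E^0(BG)\longrightarrow E^0(BB)\xrightarrow{\ \chi_g\ }\Omega .
\]
Here $\chi_g$ classifies the injection $B^*\to(\Q_p/\Z_p)^{n-h}$ dual to $g$. In particular, it takes distinct values on the first Chern classes of distinct characters of $B$. We write $\fq_g$ for the kernel of the composite, which is a prime ideal lying over $I_h$.

\begin{proposition}\label{prop:support}
Let $\fq\subset E^0(BG)$ be a prime lying over $I_h$. Then $\pi_1(E^{BG}/I_h)_\fq\ne0$ if and only if $\fq=\fq_g$ for a tuple $g$ whose centralizer is not $h$-even.
\end{proposition}
\begin{proof}
Reduce \eqref{eq:char} modulo $I_h$, take $\pi_1$, and extend scalars to $\Omega$. By flatness,
\[
\Omega\otimes_{E^0}\pi_1(E^{BG}/I_h)\cong\prod_{[g]}\Omega\otimes_{L_h^0}(L_h/I_h)^{-1}(BC_G(g)).
\]
The theory $L_h/I_h$ is obtained from $v_h^{-1}BP/I_h$ by extension of scalars. So for any finite group $H$, the module $(L_h/I_h)^*(BH)$ is free over its coefficients, with the same even and odd ranks as $K(h)^*(BH)$; see~\cite{jwops}. It injects into the cohomology of a finite skeleton of $BH$, so the augmentation ideal of $L_h^0(BH)$ acts nilpotently on it. Thus the factor of $g$ is killed by a power of $\fq_g$, and it is nonzero exactly when $C_G(g)$ is not $h$-even.
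\end{proof}

In particular, we have the following.

\begin{corollary}[Barthel--Stapleton~\cite{bscent}]\label{cor:cent}
If $G$ is $n$-even, $n\ge2$, and $g\in G$ has $p$-power order, then $C_G(g)$ is $(n-1)$-even.
\end{corollary}

\section{Central extensions at height two}\label{sec:two}

Throughout this section $n=2$. A central extension of $G$ by $\Z/p$ makes $E^{BG}$ a module over the cochains on $K(\Z/p,2)$. We show that this module has a very simple form when both groups are $2$-even. The form is preserved by products, which gives a large supply of $2$-even groups. We then find one among them that is not $3$-even.

\subsection{Modules over the cochains on $K(\Z/p,2)$}

Put $\cK=E^{K(\Z/p,2)}$. By Ravenel--Wilson~\cite{rw} and Hopkins--Lurie~\cite[Thm.~3.4.1]{hl}, this ring spectrum is even, and since $k$ is algebraically closed,
\[
\Lambda:=\pi_0\cK\cong E^0[e]/(e^p-1).
\]
The base point makes $E$ a $\cK$-algebra, with $e\mapsto1$. We regard a $\Lambda$-module $M$ as a representation of $\Z/p$, with invariants $M^e$ and coinvariants $M_e$. We call $M$ a \emph{permutation module} if it is a finite sum of copies of $\Lambda$ and $E^0$.

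We also use the Eilenberg--Moore theorem of~\cite[Thm.~5.4.8]{hl}; see also~\cite{bcsy}. If $V$ is a finite abelian $p$-group and $F$ is the fiber of a map from a $\pi$-finite space $X$ to $K(V,2)$, then naturally in $X$,
\begin{equation}\label{eq:em}
E^X\hsm_{E^{K(V,2)}}E\simeq E^F.
\end{equation}
Here $\hsm$ is the $K(2)$-local smash product.

\begin{lemma}\label{lem:realize}
Let $Y$ be an even $\cK$-module such that $\pi_0Y$ is a permutation module. Then every $\Lambda$-linear map $E^0\to\pi_0Y$ is induced by a map of $\cK$-modules $E\to Y$. In particular, $Y$ is a finite sum of copies of $\cK$ and $E$.
\end{lemma}
\begin{proof}
The groups $\Ext^s_\Lambda(E^0,\pi_0Y)=H^s(\Z/p;\pi_0Y)$ vanish for $s$ odd. The universal coefficient spectral sequence for maps $E\to Y$ is thus concentrated in even total degrees, and it collapses.
\end{proof}

\begin{lemma}\label{lem:algperm}
Let $M$ be a $\Lambda$-module such that $M$ and $M_e$ are finitely generated and free over $E^0$. Then $M$ is a permutation module.
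\end{lemma}
\begin{proof}
Put $N=1+e+\cdots+e^{p-1}$. Suppose that $Ny\notin\fm M$ for some $y\in M$. Since $N$ generates the socle of $\Lambda/\fm$, the map $y\colon\Lambda\to M$ is injective modulo $\fm$. It is therefore split over $E^0$, and hence over $\Lambda$, because $\Lambda$ is coinduced. The hypotheses pass to a complement, so we may assume that $NM\subseteq\fm M$.

The module $M/M^e\cong(e-1)M$ is the kernel of $M\to M_e$, hence free. So $M^e$ is a free summand of $M$ over $E^0$, and $NM\subseteq\fm M^e$. The map $N\colon M_e\to M^e$ is a rational isomorphism of free modules, and its cokernel $T$ is killed by $p$. As $T$ has projective dimension at most $1$ over the two-dimensional regular ring $E^0$, it has no submodule of finite length other than $0$. Hence $T$ is free over $E^0/p=k\ps{u_1}$.

The surjection $M^e/p\to T$ is an isomorphism modulo $\fm$, so it is an isomorphism, and $NM=pM^e$. Consequently $N/p$ is an idempotent on $M$, and $M=M^e\oplus M'$ with $NM'=0$. The module $M'_e$ is killed by $p$ and is a summand of $M_e$, so it vanishes. By Nakayama's lemma $M'=0$.
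\end{proof}

\begin{proposition}\label{prop:perm}
Let $\Z/p\to\widetilde G\to G$ be a central extension in which $G$ and $\widetilde G$ are $2$-even. Then $E^{BG}$, regarded as a $\cK$-module through the classifying map $BG\to K(\Z/p,2)$, is a finite sum of copies of $\cK$ and $E$.
\end{proposition}
\begin{proof}
The augmentation extends to a map $\cK/(e-1)\to E$, which is an isomorphism on even homotopy groups. Its fiber has only odd homotopy groups, each isomorphic to the trivial module $\Lambda^e$. By Lemma~\ref{lem:realize} the fiber is $\Sigma E$, so we have a cofiber sequence of $\cK$-modules
\[
\cK/(e-1)\longrightarrow E\longrightarrow\Sigma^2E.
\]
Apply $E^{BG}\hsm_\cK-$ and use \eqref{eq:em} to obtain a cofiber sequence
\[
E^{BG}/(e-1)\longrightarrow E^{B\widetilde G}\longrightarrow\Sigma^2E^{B\widetilde G}.
\]
On $\pi_0$, this exhibits $E^0(BG)_e$ as the kernel of a map between finitely generated free $E^0$-modules. Since $E^0$ has global dimension $2$, the kernel is free. Now apply Lemmas~\ref{lem:algperm} and~\ref{lem:realize}.
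\end{proof}

\subsection{Central quotients of products}

\begin{theorem}\label{thm:central}
For $1\le i\le m$, let $Z_i\subseteq G_i$ be a central subgroup of order $p$ such that $G_i$ and $G_i/Z_i$ are $2$-even. Then $(G_1\times\cdots\times G_m)/C$ is $2$-even for every subgroup $C\subseteq Z_1\times\cdots\times Z_m$.
\end{theorem}
\begin{proof}
Identify $\prod Z_i$ with $\F_p^m$, and put $X=\prod B(G_i/Z_i)$. The classifying space in question is the fiber of the composite
\[
X\longrightarrow K(\F_p^m,2)\longrightarrow K(\F_p^m/C,2).
\]
By Proposition~\ref{prop:perm} and the K\"unneth theorem, $E^X$ is a finite sum of the $E^{K(\F_p^m,2)}$-modules $E^{K(U,2)}$, where $U\subseteq\F_p^m$ is a coordinate subspace. By \eqref{eq:em}, the cochains on the classifying space are then a finite sum of spectra $E^{F_U}$, where $F_U$ is the fiber of $K(U,2)\to K(\F_p^m/C,2)$. We have
\[
F_U\simeq K(U\cap C,2)\times B\bigl(\F_p^m/(U+C)\bigr),
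\]
and the $E$-cohomology of this space is even and free.
\end{proof}

The group $P$ has center $Z\cong\Z/p$ and $P/Z\cong(\Z/p)^2$. It is good: for $p=2$ it is $\Z/2\wr\Z/2$, which is covered by~\cite{hkr}, and for $p$ odd it is a semidirect product $(\Z/p)^2\rtimes\Z/p$, which is covered by~\cite{kriz}.

\begin{corollary}\label{cor:central}
For every subgroup $C\subseteq Z^m$, the group $P^m/C$ is $2$-even. In particular, $P_m$ is $2$-even.
\end{corollary}

\subsection{Evenness depends on the height}

The same circle of ideas gives the test for odd classes that we will need.

\begin{lemma}\label{lem:odd}
Let $Z'\subseteq\widetilde H$ be a central subgroup of order $p$. Suppose that $Z'$ lies in the commutator subgroup of $\widetilde H$, but that no nontrivial element of $Z'$ is a commutator. Then $H=\widetilde H/Z'$ is not $2$-even.
\end{lemma}
\begin{proof}
Suppose that $H$ is $2$-even. Commuting elements of $H$ have commuting lifts, so for $N$ large every homomorphism $(\Z/p^N)^2\to H$ lifts to $\widetilde H$. The image of $e$ in $E^0(BH)$ therefore restricts to $1$ along all these homomorphisms, and so it equals $1$.

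By Lemma~\ref{lem:realize}, the restriction $E^{BH}\to E$ to the base point has a $\cK$-linear section. By \eqref{eq:em}, the restriction $E^{B\widetilde H}\to E^{BZ'}$ then has a section too. So the coordinate $t\in E^0(BZ')$ extends to a reduced class on $B\widetilde H$. Passing to filtration $2$ of the Atiyah--Hirzebruch spectral sequence, we see that
\[
H^2(B\widetilde H;\pi_2E)\longrightarrow H^2(BZ';\pi_2E)
\]
is nonzero. But this map is obtained by applying $\Ext(-,\pi_2E)$ to $Z'\to H_1(B\widetilde H)$, which is zero by hypothesis.
\end{proof}

Let $X=\F_p^4$, regarded as an indexing set. We identify the center of $P^X$ with the ring $\F_p^X$ of functions on $X$. The quotient by the center consists of pairs $(a,b)$ of such functions, and the commutator of elements lying over $(a,b)$ and $(a',b')$ is the function $ab'-a'b$. Let $C_{\mathrm{lin}}\subset C\subset\F_p^X$ be the subspaces of linear and of affine functions.

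\begin{theorem}\label{thm:height}
The group $G=P^X/C$ is $n$-even if and only if $n\le2$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:central}, $G$ is $2$-even. By Corollary~\ref{cor:cent}, it suffices to find an element whose centralizer is not $2$-even.

Let $a_0$ be the characteristic function of $X\setminus\{0\}$, and let $g\in G$ lie over $(a_0,0)$. Then $C_G(g)=H'/C$, where $H'\subset P^X$ consists of the elements lying over pairs $(a,b)$ with $a_0b\in C$. This condition says that $b$ agrees with a linear function away from $0$. We apply Lemma~\ref{lem:odd} to
\[
Z'=C/C_{\mathrm{lin}}\subset\widetilde H=H'/C_{\mathrm{lin}}.
\]

For each $x\in X$, some admissible $b$ has $b(x)=1$. Since $a$ is arbitrary, the characteristic function of $x$ is a commutator in $H'$. So the commutator subgroup of $H'$ is $\F_p^X$, which contains $C$.

On the other hand, a single commutator $ab'-a'b$ in $H'$ vanishes at the nonzero common zeros of two linear functions. Suppose that it equals $\ell+\gamma$, with $\ell$ linear and $\gamma$ constant. Three linear functions on $\F_p^4$ have a nonzero common zero, and evaluating there gives $\gamma=0$. Hence no nontrivial element of $Z'$ is a commutator.
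\end{proof}

\section{Extraspecial groups}\label{sec:extra}

We return to an arbitrary height $n\ge2$. We first compare two subsets of the cohomology of the center of $P_m$: the restrictions of transferred Euler classes, and the restrictions of all classes. We then prove that $P_2$ is good for $p$ odd.

\subsection{Restriction to the center}

Identify the center of $P_m$ with $Z=\Z/p$. Put $\bar E=E^0/p$, and let
\[
R_m\subseteq\bar E\ps{t}/[p](t)=E^0(BZ)/p
\]
be the image of $E^0(BP_m)$. For $j\ge0$, let $S_j$ be the $\bar E$-subalgebra generated by $t^{p^j}$. It is finite over $\bar E$, so it contains all power series in $t^{p^j}$.

\begin{lemma}\label{lem:upper}
If $P_m$ is HKR-good at height $n$, then $R_m\subseteq S_m$.
\end{lemma}
\begin{proof}
The hypothesis implies that $P_m$ is $n$-even. By Nakayama's lemma, $E^0(BP_m)$ is then spanned over $E^0$ by transferred Euler classes.

Let $H$ be a proper subgroup. As $Z$ is the Frattini subgroup of $P_m$, the subgroup $ZH$ is proper too. Since $Z$ is central, the double coset formula reads
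\[
(\tr_H^{P_m}y)|_Z=[P_m:ZH]\cdot\tr_{Z\cap H}^Z(y|_{Z\cap H}),
\]
and this vanishes modulo $p$.

It remains to consider Euler classes of $P_m$ itself. An irreducible representation is either trivial on $Z$, or has dimension $p^m$ with $Z$ acting by scalars. Its Euler class restricts to $0$ or to $([j](t))^{p^m}$ for some $j$, and modulo $p$ this is a power series in $t^{p^m}$.
\end{proof}

\begin{lemma}\label{lem:lower}
For all $m\ge1$, we have $u_1^{m-1}S_1\subseteq R_m$.
\end{lemma}
\begin{proof}
The Euler class of a suitable $p$-dimensional representation of $P$ restricts to $t^p$, which proves the case $m=1$.

For $m>1$, let $\mu\colon P\times P_{m-1}\to P_m$ be the quotient map. The preimage of the center is $Z\times Z$, on which $\mu$ is addition. The automorphism $(z_1,z_2)\mapsto(z_1,z_1+z_2)$ identifies addition with the second projection. Suppose that $y\in E^0(BP)$ and $y'\in E^0(BP_{m-1})$ restrict to $f$ and $g$. By Proposition~\ref{prop:push},
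\begin{equation}\label{eq:conv}
\mu_!(y\times y')|_Z=\theta\bigl(f(s)\,g(t-_\G s)\bigr),
\end{equation}
where $\theta$ acts on the variable $s$.

We now work modulo $p$. There is a power series $\delta(s)$ in $s^p$ with $[p](s)=s^p\delta(s)$. By the case $m=1$ we may take $f=\delta$, and by induction we may take $g$ to be any element of $u_1^{m-2}S_1$. Then $g(t-_\G s)\equiv g(t)$ modulo $s^p$, and $s^p$ annihilates $\delta(s)$. So \eqref{eq:conv} equals $\theta(\delta)g(t)$. Finally, \eqref{eq:omega} gives
\[
\theta(\delta)=\Res\frac{\omega(s)}{s^p}=u_1.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:nothkr}
If $p^{m-1}>m$, then $P_m$ is not HKR-good at any height $n\ge2$.
\end{theorem}
\begin{proof}
Put $a=p^{n-1}-1$, $b=p^{m-1}$, and $\tau=t^p$. Note that $a$ is positive and prime to $b$. Consider
\[
z=u_1^{m-1}\tau^{(b-m)a},
\]
which lies in $R_m$ by Lemma~\ref{lem:lower}. By Lemma~\ref{lem:upper}, it suffices to show that $z\notin S_m$. Suppose otherwise. As $b>m$, the element $z$ vanishes at $t=0$, so $z\in\tau^bS_m$.

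Set $u_2=\cdots=u_{n-1}=0$. The series $\delta=[p](t)/t^p\in k\ps{u_1,\tau}$ becomes a unit multiple of $u_1$ when $\tau=0$, and a unit multiple of $\tau^a$ when $u_1=0$. Solving $\delta=0$ for $u_1$ therefore defines a ring map
\[
\bar E\ps{t}/[p](t)\longrightarrow k\ps{t}
\]
which fixes $t$ and sends $u_1$ to a series $w\in k\ps{\tau}$ of $\tau$-adic valuation $a$. The image of $z$ has valuation $(b-1)a$.

Since $b$ is a power of $p$, we have $w^b\in k\ps{\tau^b}$. So the image of $\tau^bS_m$ lies in
\[
\sum_{i=0}^{b-1}w^i\,\tau^b\,k\ps{\tau^b}.
\]
Nonzero elements of different summands have valuations that are distinct modulo $b$. Every nonzero element of the sum thus has valuation $ia+jb$ with $0\le i<b$ and $j\ge1$. But $ia+jb=(b-1)a$ forces $i=b-1$ and $j=0$, a contradiction.
\end{proof}

The inequality $p^{m-1}>m$ holds exactly for $m\ge2$ when $p$ is odd, and for $m\ge3$ when $p=2$.

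\subsection{The group of order $p^5$}

In this subsection $p$ is odd. Let $\tK=E/(u_1,\ldots,u_{n-1})$ be the integral lift of Morava $K$-theory, so that $\tK^0=W$. We regard $\G$ as a formal group over $W$. If $H$ is $n$-even, then $\tK^0(BH)=W\otimes_{E^0}E^0(BH)$ is a finite free $W$-algebra.

\begin{theorem}[{Kriz~\cite[Thm.~2.1]{kriz}}]\label{thm:kriz}
Let $H$ be an $n$-even subgroup of index $p$ in a $p$-group $G$. Then $G$ is $n$-even if and only if $H^1(G/H;\tK^0(BH))=0$.
\end{theorem}

For an action of $\Z/p$ on a torsion-free $W$-module, $H^1$ is isomorphic to the torsion submodule of the coinvariants.

Put $S=\tK^0(BZ)=W\ps{c}/[p](c)$, the Hopf algebra of functions on $\G[p]$. If $M$ is an $S$-comodule with coaction $\psi$, then $\Z/p$ acts on $M\otimes_WS$ through the $S$-linear automorphism $\sigma$ extending $\psi$. We say that $M$ is \emph{acyclic} if
\[
H^1(\Z/p;M\otimes_WS)=0.
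\]
As $S$ is flat, an extension of acyclic comodules is acyclic.

\begin{lemma}\label{lem:acyclic}
Let $R$ be a discrete valuation ring which is finite and free over $W$, and let $H\subseteq\G_R[p]$ be a finite flat subgroup scheme. Then $\cO(\G_R[p]/H)$, with the coaction given by translation, is acyclic.
\end{lemma}
\begin{proof}
Let $q\colon\G_R\to\G'=\G_R/H$ be the quotient map, and let $f\colon\G'\to\G_R$ be the isogeny with $fq=[p]$. Choose a coordinate $s$ on $\G'$. Put $S_R=R\otimes_WS$ and $c'=q(c)\in S_R$. Then $S_R/c'=\cO(H)$ is free over $W$, and
\[
\cO(\G_R[p]/H)\otimes_WS=S_R\ps{s}/f(s),\qquad\sigma(s)=s+_{\G'}c'.
\]
The same formula defines an action of $\Z/p$ on $S_R\ps{s}$. It fixes $f(s)$, because $f(c')=[p](c)=0$.

Let $\nu=\prod_{i=0}^{p-1}\sigma^i(s)$. Modulo the maximal ideal of $S_R$ this is $s^p$, so $1,s,\ldots,s^{p-1}$ is a basis of $S_R\ps{s}$ over the invariant subring $S_R\ps{\nu}$. We have $\sigma(s)=s+c'v$ for a unit $v$, and hence
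\[
(\sigma-1)s^i=c'w_i,\qquad w_i=v\sum_{j=0}^{i-1}\sigma(s)^js^{i-1-j}.
\]
Modulo the maximal ideal of $S_R$ we have $w_i\equiv ivs^{i-1}$. Thus $w_1,\ldots,w_{p-1},s^{p-1}$ is another basis, and the coinvariants of $S_R\ps{s}$ are
\[
U\cong(S_R/c')\ps{\nu}^{\oplus(p-1)}\oplus S_R\ps{\nu}.
\]
This is a finite free $W\ps{\nu}$-module.

The coinvariants of $S_R\ps{s}/f(s)$ are $U/fU$, which is finite over $W$. So $f$ acts on the free $k\ps{\nu}$-module $U/p$ with cokernel of finite length, and hence injectively. It follows that $U/fU$ is torsion-free.
\end{proof}

The multiplication map $P\times Z\to P$ makes $A=\tK^0(BP)$ an $S$-comodule algebra.

\begin{proposition}\label{prop:filtration}
The comodule $A$ is acyclic.
\end{proposition}
\begin{proof}
We construct a filtration of $A$ whose quotients are covered by Lemma~\ref{lem:acyclic}.

Let $R=W\ps{y}/([p](y)/y)$. This is a discrete valuation ring by Eisenstein's criterion. Let $H\subset\G_R[p]$ be the subgroup scheme of order $p$ generated by $y$, and put $T=\cO(\G_R[p]/H)$. Then $T$ is the $R$-subalgebra of $R\ps{t}/[p](t)$ generated by
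\[
s=\prod_{j=0}^{p-1}(t+_\G[j](y)).
\]
It is also the ring of invariants of $t\mapsto t+_\G y$, since it is a summand over $R$ and the two agree after inverting $p$.

The maximal subgroups $B_0,\ldots,B_p$ of $P$ are elementary abelian of rank $2$ and contain $Z$. For each $i$, choose a character of $B_i$ extending the standard character of $Z$, and a nontrivial character of $B_i/Z$. Call their Chern classes $t$ and $y$. Restriction gives maps of comodule algebras
\[
\rho_i\colon A\longrightarrow\tK^0(BB_i)\longrightarrow R\ps{t}/[p](t),\qquad\rho_Z\colon A\longrightarrow\tK^0(BZ).
\]
These are jointly injective. Indeed, $A$ is torsion-free and is detected rationally on abelian subgroups by~\cite[Thm.~A]{hkr}, and $\tK^0(BB_i)$ embeds in the product of $R\ps{t}/[p](t)$ and $\tK^0(BZ)$.

The image of $\rho_i$ is $T$. It lies in $T$ because it is invariant under conjugation by $P$. It contains $y$, which extends to a character of $P$. It also contains $s$, which is the Euler class of a $p$-dimensional irreducible representation.

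Now let $I\subseteq A$ be an ideal which is also a subcomodule. Then $\rho_i(I)$ is a translation invariant ideal in the Hopf algebra $T$. By the fundamental theorem on Hopf modules, it is extended from an ideal of $R$. So $\rho_i(I)$ is either zero or isomorphic to $T$ as a comodule, and it is acyclic.

Put $A'=\bigcap_{i=1}^p\ker\rho_i$ and $A''=A'\cap\ker\rho_Z$, and consider the filtration
\[
A\supseteq\ker\rho_1\supseteq\ker\rho_1\cap\ker\rho_2\supseteq\cdots\supseteq A'\supseteq A''\supseteq0.
\]
By the previous paragraph, the first $p$ quotients are acyclic, and so is $A''\cong\rho_0(A'')$. It remains to identify $A'/A''\cong\rho_Z(A')$.

Let $L$ be a character of $P$ with kernel $B_0$, and put $x=c_1(L)$. Then $\rho_0(x)=\rho_Z(x)=0$, while $\rho_i(x)$ is a nonzero element of $R$ for $i\ge1$. Hence $A'=\ann(x)$. By the Gysin sequence, $\ann(x)$ is the image of $\tK^1(Y)$ under integration along the fiber, where $Y\to BP$ is the circle bundle of $L$. The space $Y$ is a mapping torus with fiber $BB_0$. So $\tK^1(Y)$ is a quotient of $\tK^0(BB_0)$, and the composite $\tK^0(BB_0)\to A$ is the transfer. Thus $A'$ is the image of $\tr_{B_0}^P$.

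Finally, $\rho_Z\circ\tr_{B_0}^P$ is $p$ times the restriction from $B_0$ to $Z$, and this restriction is surjective. Therefore $\rho_Z(A')=p\,\cO(\G[p])$, which is acyclic by Lemma~\ref{lem:acyclic} with $H=0$.
\end{proof}

\begin{theorem}\label{thm:good}
For $p$ odd, the group $P_2$ is good.
\end{theorem}
\begin{proof}
Choose generators $b,\sigma$ of the second factor $P$ of $P_2$ such that $\sigma b\sigma^{-1}=zb$, where $z$ generates $Z$. The first factor and $b$ generate a subgroup $H=P\times\langle b\rangle$ of index $p$. It is $n$-even, and $\sigma$ acts on it by $(g,b^i)\mapsto(gz^i,b^i)$. The induced action on $\tK^0(BH)=A\otimes_WS$ is the one defined above. Now apply Proposition~\ref{prop:filtration} and Theorem~\ref{thm:kriz}.
\end{proof}

Corollary~\ref{cor:central} and Theorems~\ref{thm:nothkr} and~\ref{thm:good} together prove the first theorem of the introduction.

\section{The projective dimension of complex bordism}\label{sec:bordism}

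In this section we bound the projective dimension of $MU_*(BG)$ from below. We do so by bounding the flat dimension of the uncompleted homology $E_*(BG)=\pi_*(E\wedge BG_+)$ at a suitable height. An abelian subgroup of rank $r$ contributes $r$ to this dimension, and an odd class in its centralizer contributes one more.

\subsection{Commutative algebra}

Call a map of $E$-modules a \emph{ghost} if it is zero on homotopy groups. The following is a standard form of the ghost lemma; compare~\cite{christensen}.

\begin{lemma}\label{lem:ghost}
Let $N$ be an $E$-module such that $\pi_*N$ has flat dimension at most $d$. If $f\colon Q_0\to\cdots\to Q_{d+1}$ is a composite of $d+1$ ghosts, then $N\wedge_Ef$ is a ghost.
\end{lemma}
\begin{proof}
For $d=0$ this follows from the K\"unneth isomorphism. For $d>0$, choose a cofiber sequence $N_1\to F\to N$ with $F$ free and $\pi_*F\to\pi_*N$ surjective. Then $\pi_*N_1$ has flat dimension at most $d-1$. By induction, the image in $\pi_*(N\wedge_EQ_d)$ of any class in $\pi_*(N\wedge_EQ_0)$ lifts to $F\wedge_EQ_d$. It therefore dies at the next step.
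\end{proof}

For an ideal $\mathfrak a$ in $\pi_0$ of an $E_\infty$-ring, generated by $a_1,\ldots,a_r$, write $\Gamma_{\mathfrak a}$ for the composite of the functors $M\mapsto\fib(M\to M[a_i^{-1}])$. The map $\Gamma_{\mathfrak a}M\to M$ is the universal map from a module whose homotopy groups are $\mathfrak a$-power torsion. Up to a shift, $\pi_*\Gamma_\fm E$ is the injective hull of $E_*/\fm$. For a perfect $E$-module $M$ we thus have
\begin{equation}\label{eq:matlis}
\pi_*\Gamma_\fm(M^\vee)\cong\Hom_{E_*}(\pi_*M,\pi_*\Gamma_\fm E),
\end{equation}
and the right hand side is a faithful functor of $\pi_*M$.

Put $A=E^0(BG)$, a finite $E^0$-algebra. Let $J\subset A$ be the ideal generated by the Chern classes $c_i$, $i>0$, of the regular representation. Each $c_i$ is nilpotent on every finite skeleton of $BG$. So $E\wedge BG_+$, as a module over $E^{BG}$ through the cap product, has $J$-power torsion homotopy groups.

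\begin{proposition}\label{prop:flatdim}
Let $2\le h<n$, and let $\fq\subset A$ be a prime over $I_h$ such that $A/(\fq+J)$ has finite length. Suppose that $u_{h-1}$ annihilates a nonzero element of $\pi_*(E^{BG}/I_{h-1})_\fq$. Then $E_*(BG)$ has flat dimension at least $n-h+1$ over $E_*$.
\end{proposition}
\begin{proof}
Put $L=E^{BG}/I_{h-1}$. We suppress suspensions from the notation.

We first factor a nonzero class of $\pi_*L$ through a $\fq$-power torsion module. After clearing denominators, we have a class $a\in\pi_*L$ which is killed by $u_{h-1}$ and is nonzero at $\fq$. It lifts to $K_0=\fib(u_{h-1}\colon L\to L)$. The finitely generated $A$-module $\pi_*K_0$ is $I_h$-power torsion, and $\fq$ is minimal over $I_hA$. So $(\pi_*K_0)_\fq$ is killed by a power of $\fq$.

Let $f_1,\ldots,f_l$ generate $\fq$. After multiplying our lift by an element of $A\setminus\fq$, it is killed by a power $f_1^{N_1}$, and it lifts further to $K_1=\fib(f_1^{N_1}\colon K_0\to K_0)$. Repeat this with $f_2,\ldots,f_l$. We obtain maps of $E^{BG}$-modules
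\[
E^{BG}\longrightarrow K\longrightarrow L,
\]
where $K=K_l$ is perfect over $E$ and $\pi_*K$ is $\fq$-power torsion. The composite $\varphi$ sends $1$ to a multiple of $a$ by an element outside $\fq$, so it is not a ghost. By \eqref{eq:matlis}, $\Gamma_\fm(\varphi^\vee)$ is not a ghost either.

Put $N=E\wedge BG_+$ and $Q=(E/I_{h-1})^\vee$, and consider the maps of $E^{BG}$-modules
\[
N\wedge_EQ\longrightarrow L^\vee\longrightarrow K^\vee\longrightarrow(E^{BG})^\vee.
\]
The first is a $K(n)$-equivalence, so it becomes an equivalence after applying $\Gamma_\fm$. Since $N\wedge_EQ$ is $J$-power torsion, its map to $K^\vee$ factors through $\Gamma_J(K^\vee)$. This module is both $J$-power and $\fq$-power torsion, and hence $\fm$-power torsion by our hypothesis on $\fq+J$. The whole composite therefore lifts to $\Gamma_\fm((E^{BG})^\vee)$. By the universal property of $\Gamma_\fm$, the resulting map
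\[
N\wedge_E\Gamma_\fm Q\longrightarrow N\wedge_EQ\longrightarrow\Gamma_\fm\bigl((E^{BG})^\vee\bigr)
\]
is identified with $\Gamma_\fm(\varphi^\vee)$. We conclude that $N\wedge_E\Gamma_\fm Q\to N\wedge_EQ$ is not a ghost.

Now $Q$ is a suspension of $E/I_{h-1}$, and $\Gamma_\fm Q\to Q$ is the composite of the $n-h+1$ maps
\[
\Gamma_{(u_{h-1},\ldots,u_{n-1})}Q\longrightarrow\cdots\longrightarrow\Gamma_{(u_{h-1})}Q\longrightarrow Q.
\]
The sequence $u_{h-1},\ldots,u_{n-1}$ is regular on $\pi_*Q$, so the homotopy groups of consecutive terms are concentrated in opposite parities. Each map is thus a ghost, and Lemma~\ref{lem:ghost} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:rank}
\leavevmode
\begin{enumerate}
\item Let $0<h<n$, and let $g$ be a commuting $(n-h)$-tuple generating an abelian $p$-group $B$ of rank $n-h$. Then $A/(\fq_g+J)$ has finite length.
\item Let $\fq\subset A$ be a prime over $I_h$ such that $A/(\fq+J)$ has finite length. If $\fq$ contains the kernel of the restriction to an abelian $p$-subgroup $B'$, then $B'$ has rank at least $n-h$.
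\end{enumerate}
\end{lemma}
\begin{proof}
(1) The image $R$ of $\chi_g\colon E^0(BB)\to\Omega$ is a domain which is finite over $A/\fq_g$. By lying over, it suffices to show that every prime $\mathfrak r\subset R$ containing $J$ contains $\fm$.

For $\lambda\in B^*$, let $x_\lambda\in R$ be its first Chern class. The $x_\lambda$ are the Chern roots of the regular representation of $G$, so they lie in $\mathfrak r$. Modulo $I_h$, the Weierstrass polynomial of $[p](t)$ has degree $p^n$ and is a polynomial in $t^{p^h}$. The $x_\lambda$ with $\lambda^p=1$ are $p^{n-h}$ distinct roots of it, so over $R$ it equals $\prod_{\lambda^p=1}(t-x_\lambda)^{p^h}$. Modulo $\mathfrak r$ this is $t^{p^n}$, whence $\fm\subseteq\mathfrak r$.

(2) By lying over, $E^0(BB')$ has a quotient domain $R'$ which is a finite extension of $A/\fq$. It is local of dimension $n-h$, and $R'/J$ has finite length. The image of $J$ lies in the image of the augmentation ideal of $E^0(BB')$, which is generated by $\operatorname{rank}(B')$ elements. The claim follows from Krull's height theorem.
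\end{proof}

\subsection{Landweber's conjecture}

\begin{theorem}\label{thm:pd}
Suppose that $G$ has an abelian $p$-subgroup of rank $r\ge1$ whose centralizer is not good. Then $MU_*(BG)$ has projective dimension at least $r+1$ over $MU_*$.
\end{theorem}
\begin{proof}
Consider the pairs $(B,h)$ in which $B$ is an abelian $p$-subgroup of rank at least $r$ and $C_G(B)$ is not $h$-even. Choose one with $h$ minimal. Then $h\ge2$, because every finite group is $1$-even. We work at height $n=h+\operatorname{rank}(B)$. Let $g$ be a generating $(n-h)$-tuple of $B$, and put $\fq=\fq_g$. By Lemma~\ref{lem:rank}(1), $A/(\fq+J)$ has finite length.

We claim that $u_{h-1}$ is not injective on $M_*=\pi_*(E^{BG}/I_{h-1})_\fq$. Suppose that it is. Then
\[
M_1/u_{h-1}\cong\pi_1(E^{BG}/I_h)_\fq,
\]
which is nonzero by Proposition~\ref{prop:support}. Hence $M_1[u_{h-1}^{-1}]\ne0$, so the support of $M_1$ contains a prime $\fq'\subset\fq$ with $u_{h-1}\notin\fq'$. Such a prime lies over $I_{h-1}$. By Proposition~\ref{prop:support} at height $h-1$, we have $\fq'=\fq_{g'}$ for a tuple $g'$ whose centralizer is not $(h-1)$-even. Let $B'$ be the subgroup generated by $g'$. The kernel of restriction to $B'$ lies in $\fq'\subset\fq$, so $B'$ has rank at least $n-h\ge r$ by Lemma~\ref{lem:rank}(2). This contradicts the minimality of $h$ and proves the claim.

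By Proposition~\ref{prop:flatdim}, $E_*(BG)$ has flat dimension at least $n-h+1\ge r+1$. Since $E$ is Landweber exact, $\Tor_i^{MU_*}(E_*,MU_*(BG))=0$ for $i>0$. A projective resolution of $MU_*(BG)$ thus base changes to a projective resolution of $E_*(BG)$, and the theorem follows.
\end{proof}

In particular, if all elements of order $p$ in a $p$-group $G$ are central, then $G$ can satisfy Landweber's conjecture only if it is good.

\begin{corollary}\label{cor:landweber}
For every prime $p$, there is a group $G$ of order $p^{13}$ and rank $9$ such that $MU_*(BG)$ has projective dimension at least $10$.
\end{corollary}
\begin{proof}
Let $e_1,\ldots,e_4$ be the standard basis of $\F_p^4$, and write $\bar v$ for the reduction of $v\in(\Z/p^2)^4$ modulo $p$. Define a group structure on the set $\widetilde G=(\Z/p^2)^4\times\bigwedge^2\F_p^4$ by
\[
(v,w)(v',w')=\Bigl(v+v',\ w+w'+\sum_{i<j}\bar v_i\bar v'_j\,e_i\wedge e_j\Bigr).
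\]
The commutator of $(v,w)$ and $(v',w')$ is $(0,\bar v\wedge\bar v')$. Let $Z'$ be generated by $e_1\wedge e_2+e_3\wedge e_4$, and put $G=\widetilde G/Z'$. This group has order $p^{13}$.

The subgroup $Z'$ lies in the commutator subgroup of $\widetilde G$, and none of its nonzero elements is a decomposable $2$-vector. By Lemma~\ref{lem:odd}, $G$ is not good. An element of order $p$ in $G$ has $\bar v=0$, and the elements with $\bar v=0$ form a central subgroup isomorphic to $(\Z/p)^9$. So $G$ has rank $9$, and Theorem~\ref{thm:pd} applies with $r=9$.
\end{proof}

\begin{thebibliography}{BCSY24}

\bibitem[BCSY24]{bcsy} T.~Barthel, S.~Carmeli, T.~M. Schlank, and L.~Yanovski, \emph{The chromatic Fourier transform}, Forum Math. Pi \textbf{12} (2024), e8.

\bibitem[BS16]{bscent} T.~Barthel and N.~Stapleton, \emph{Centralizers in good groups are good}, Algebr. Geom. Topol. \textbf{16} (2016), 1453--1472.

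\bibitem[BS17]{bs} T.~Barthel and N.~Stapleton, \emph{Brown--Peterson cohomology from Morava $E$-theory}, with an appendix by J.~Hahn, Compos. Math. \textbf{153} (2017), 780--819; arXiv:1509.05678.

\bibitem[Bog88]{bogomolov} F.~A. Bogomolov, \emph{The Brauer group of quotient spaces by linear group actions}, Math. USSR-Izv. \textbf{30} (1988), 455--485.

\bibitem[Chr98]{christensen} J.~D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem[Gui08]{guillot} P.~Guillot, \emph{Addendum to the paper ``The Chow rings of $G_2$ and $\mathrm{Spin}(7)$''}, J. Reine Angew. Math. \textbf{619} (2008), 233--235.

\bibitem[HKR00]{hkr} M.~J. Hopkins, N.~J. Kuhn, and D.~C. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000), 553--594.

\bibitem[HL13]{hl} M.~J. Hopkins and J.~Lurie, \emph{Ambidexterity in $K(n)$-local stable homotopy theory}, preprint, 2013.

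\bibitem[HS99]{hs} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.

\bibitem[JW75]{jwops} D.~C. Johnson and W.~S. Wilson, \emph{$BP$ operations and Morava's extraordinary $K$-theories}, Math. Z. \textbf{144} (1975), 55--75.

\bibitem[JW85]{jw} D.~C. Johnson and W.~S. Wilson, \emph{The Brown--Peterson homology of elementary $p$-groups}, Amer. J. Math. \textbf{107} (1985), 427--453.

\bibitem[JWY94]{jwy} D.~C. Johnson, W.~S. Wilson, and D.~Y. Yan, \emph{Brown--Peterson homology of elementary $p$-groups II}, Topology Appl. \textbf{59} (1994), 117--136.

\bibitem[Kri97]{kriz} I.~Kriz, \emph{Morava $K$-theory of classifying spaces: some calculations}, Topology \textbf{36} (1997), 1247--1273.

\bibitem[KL00]{krizlee} I.~Kriz and K.~P. Lee, \emph{Odd-degree elements in the Morava $K(n)$ cohomology of finite groups}, Topology Appl. \textbf{103} (2000), 229--241.

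\bibitem[Lan71]{landweber} P.~S. Landweber, \emph{Complex bordism of classifying spaces}, Proc. Amer. Math. Soc. \textbf{27} (1971), 175--179.

\bibitem[RW80]{rw} D.~C. Ravenel and W.~S. Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. \textbf{102} (1980), 691--748.

\bibitem[Sal84]{saltman} D.~J. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. \textbf{77} (1984), 71--84.

\bibitem[Sch07]{schuster} B.~Schuster, \emph{Morava $K$-theory of classifying spaces}, Habilitationsschrift, 2007.

\bibitem[SY01]{sy1} B.~Schuster and N.~Yagita, \emph{Transfers of Chern classes in $BP$-cohomology and Chow rings}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1039--1054.

\bibitem[SY04]{sy2} B.~Schuster and N.~Yagita, \emph{Morava $K$-theory of extraspecial $2$-groups}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1229--1239.

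\bibitem[Sta13]{stapleton} N.~Stapleton, \emph{Transchromatic generalized character maps}, Algebr. Geom. Topol. \textbf{13} (2013), 171--203.

\bibitem[Str00]{strickland} N.~P. Strickland, \emph{$K(n)$-local duality for finite groups and groupoids}, Topology \textbf{39} (2000), 733--772.

\end{thebibliography}

\end{document}
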